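\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\GKdim}{\operatorname{GKdim}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Mbar}{\overline{M}_{\mathrm{quint}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Noncommutative projective 3-spaces\\ with infinitely many points}
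\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Noncommutative projective planes correspond to $3\times3\times3$ tensors
satisfying a rank condition. We prove an analogue in the next dimension:
a $4\times4\times4\times4$ tensor which satisfies explicit rank conditions
and has infinitely many points defines a Koszul AS-regular $\bZ$-algebra of
dimension 4. These tensors are semistable, so that the resulting
noncommutative projective 3-spaces have a compact moduli scheme.
\end{abstract}

\section{Introduction}

We work over an algebraically closed field $\bk$ of arbitrary characteristic.
Regularity in the sense of Artin and Schelter \cite{AS} requires a complex
to be exact in infinitely many degrees. In dimension 3, Artin, Tate and
Van den Bergh \cite{ATV1} reduced it to a nondegeneracy condition on the
relations. In the form given by Bondal and Polishchuk \cite{BP},
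quadratic AS-regular $\bZ$-algebras of dimension 3 correspond to
\emph{geometric quadruples}, that is, to tensors in
$V_0\otimes V_1\otimes V_2$ all of whose contractions by nonzero linear
forms have rank at least two. This is what allows Abdelgadir, Okawa and
Ueda \cite{AOU} to compactify the moduli of noncommutative projective
planes by geometric invariant theory.

In higher dimensions, a Koszul AS-regular algebra still comes from a tensor,
called its \emph{potential} \cite{BP,DV,BSW}. The difficulty is to decide
which potentials give regular algebras. In dimension 4 this has been done
family by family. For Sklyanin algebras it is the theorem of Smith and
Stafford \cite{SS}. The Calabi--Yau deformations of the polynomial ring are
classified in \cite{Pym}, and many further components of the moduli are
found in \cite{BILN,Cl}. The usual proofs of regularity use normal elements,
Ore extensions, twists, or Gr\"obner bases. Semicontinuity only shows that
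Koszulity holds on a countable intersection of open sets
\cite[Chapter 6]{PP}.

In this paper, we give a criterion in dimension 4 which involves only the
quadratic relations. Let $V_0,\dots,V_3$ be vector spaces of dimension 4,
with indices read modulo 4, and let
$w\in V_0\otimes V_1\otimes V_2\otimes V_3$.
Let $R_i\subset V_i\otimes V_{i+1}$ be the space of contractions of $w$ in
the other two factors, and $A(w)$ be the $\bZ$-algebra with generators
$A_{i,i+1}=V_i$ and relations $R_i$.

\begin{definition}\label{df:geometric}
The quintuple $(V_0,V_1,V_2,V_3,\bk w)$ is \emph{geometric} if the following
hold for every $i$:
\begin{enumerate}
\item $\dim R_i=6$, and no nonzero element of $V_i^\vee$ contracts $w$ to zero.
\item For every subspace $U\subset V_i$ of dimension 1 or 2, one has
\begin{align}\label{eq:rank}
 \dim R_i\cap(U\otimes V_{i+1})<\dim U,\qquad
 \dim R_{i-1}\cap(V_{i-1}\otimes U)<\dim U.
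\end{align}
\end{enumerate}
Its \emph{point scheme} is the zero scheme of $R_0$ in
$\bP(V_0^\vee)\times\bP(V_1^\vee)$.
\end{definition}

Here $\bP(-)$ is the space of one-dimensional subspaces. For $\dim U=1$,
the condition \eqref{eq:rank} says that no relation has rank one.
The point scheme is cut out by six equations of bidegree $(1,1)$ in
$\bP^3\times\bP^3$. As Van den Bergh observed \cite{VdB}, it is therefore
either infinite or of length 20. The commutative $\bP^3$ corresponds to the
determinant, which is geometric since
$\Lambda^2V\cap(U\otimes V)=\Lambda^2U$. Our main result is the following:

\begin{theorem}\label{th:main}
\leavevmode
\begin{enumerate}
\item\label{it:regular}
If $w$ is geometric and its point scheme is infinite, then $A(w)$ is a
quadratic AS-regular $\bZ$-algebra of dimension 4. In particular, it is
Koszul and $\dim A(w)_{i,i+m}=\binom{m+3}{3}$ for all $m\ge0$.
\item\label{it:bijection}
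The assignment $w\mapsto A(w)$ is a bijection from the isomorphism classes of
geometric quintuples with infinite point scheme to those of quadratic
AS-regular $\bZ$-algebras of dimension 4 which satisfy \eqref{eq:rank} and
have infinite point scheme. The condition \eqref{eq:rank} is automatic for
those coming from Noetherian Cohen--Macaulay graded algebras.
\item\label{it:semistable}
Every geometric $w$ is semistable for the action of $\prod_{i=0}^3\SL(V_i)$.
\end{enumerate}
\end{theorem}

The counterpart of the hypothesis on the point scheme is automatic in
dimension 3, where there is always at least a cubic curve of points.
In dimension 4 it holds for Sklyanin algebras, for skew polynomial rings,
and for every algebra which maps onto a quadratic AS-regular algebra of
dimension 2 or 3 with polynomial growth. No assumption is made on the curve
of points, which may be singular, reducible, or non-reduced.

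For graded algebras, the first statement takes the following form. A tensor
$w\in V^{\otimes4}$ is a \emph{twisted superpotential} if moving its first
factor to the end has the same effect as applying some $\varphi\in\GL(V)$ to
its last factor.

\begin{corollary}\label{cr:graded}
Let $w\in V^{\otimes 4}$ be a geometric twisted superpotential. Then the
algebra $TV/(R_0)$ either has exactly 20 points counted with multiplicity, or
is a Koszul AS-regular algebra of dimension 4 with Hilbert series
$(1-t)^{-4}$.
\end{corollary}

Two questions are left open. We do not know whether a geometric potential
with exactly 20 points is always regular, although regular examples exist
\cite{VdB,CS}. We also do not prove that the algebras in
Theorem \ref{th:main} are Noetherian or are domains.

The proof takes place over the Frobenius algebra $E$ defined by $w$.
Points give $E$-modules with dimensions $(1,3,3,1)$, and relations of rank
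two give $E$-modules with dimensions $(1,2,1)$, which we call lines. For
algebras already known to be regular, this geometry is developed in
\cite{LS,SV1,SV2}, and its translation to $E$ is due to Smith \cite{Sm}.
A point on a line produces a new line. A degree computation shows that if the
first line meets a curve of points, then so does the second. By an induction
similar to the one for Koszul filtrations \cite{CTV}, all these lines have
linear resolutions. To pass from lines to simple modules, we let the line
move in a complete curve. A failure of Koszulity would then exhibit a trivial
bundle as a quotient of a sum of ample line bundles.

The plan of the paper is as follows: Section \ref{sc:frobenius} introduces
the algebra $E$. Points and lines are studied in Section \ref{sc:lines}.
The criterion for Koszulity is given in Section \ref{sc:koszul}, and the
first two parts of Theorem \ref{th:main} are proved in
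Section \ref{sc:proof}. Section \ref{sc:moduli} treats semistability and the
compact moduli.

\section{Potentials and Frobenius algebras}\label{sc:frobenius}

We follow the conventions of \cite{AOU} on $\bZ$-algebras. A right module
over a connected $\bZ$-algebra $A=\bigoplus_{i\le j}A_{ij}$ is a graded space
$M=\bigoplus M_j$ with $M_jA_{jk}\subset M_k$. We write $P_i=e_iA$, and $S_i$
for the simple module in degree $i$.

\begin{definition}
A connected $\bZ$-algebra $A$ is a \emph{quadratic AS-regular $\bZ$-algebra
of dimension 4} if every $S_i$ has a minimal resolution
\begin{align}\label{eq:resolution}
 0\to P_{i+4}\to P_{i+3}^4\to P_{i+2}^6\to P_{i+1}^4\to P_i\to S_i\to0
\end{align}
and $\bigoplus_{a,j}\Ext^a(S_i,P_j)$ is one-dimensional.
\end{definition}

A module $N$ over a connected $\bZ$-algebra which is generated in degree $i$
is \emph{linear} if
\begin{align}
 T_a(N)_j:=\Tor_a(N,S_j)=0\qquad\text{whenever } j-i\ne a.
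\end{align}
The vanishing is automatic for $j-i<a$. The algebra is \emph{Koszul} if every
$S_i$ is linear. We use the following standard facts, for which we refer to
\cite{BP}, \cite[Section 2]{BGS}, \cite{PP} and \cite{Sm}.
\begin{itemize}
\item A Koszul algebra is quadratic, and its quadratic dual is Koszul.
The minimal resolutions of the simple modules are the Koszul complexes.
\item A Koszul algebra with resolutions \eqref{eq:resolution} is AS-regular
if and only if its quadratic dual $E$ is \emph{Frobenius}, that is, all the
products $E_{i,i+p}\times E_{i+p,i+4}\to E_{i,i+4}\cong\bk$ are perfect pairings.
\end{itemize}

Fix a geometric $w$, and let $w_i\in V_i\otimes\dots\otimes V_{i+3}$ for
$i\in\bZ$ be its cyclic permutations. For $0\le p\le4$, let
\begin{align}
 W_i^p\subset V_i\otimes\dots\otimes V_{i+p-1}
\end{align}
be the space of contractions of $w_i$ in the last $4-p$ factors. Then
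$W_i^2=R_i$, $\dim W_i^p=\binom4p$, and
$W_i^{p+q}\subset W_i^p\otimes W_{i+p}^q$. Hence the spaces
\begin{align}
 E_{i,i+p}=(W_i^p)^\vee
\end{align}
form a $\bZ$-algebra $E$ generated by $E_{i,i+1}=V_i^\vee$. It satisfies
$E_{i+4,j+4}=E_{ij}$. Write $\la-\ra\colon E_{i,i+4}\to\bk$ for the evaluation
on $w_i$. By construction, $(a,b)\mapsto\la ab\ra$ is a perfect pairing
between $E_{i,i+p}$ and $E_{i+p,i+4}$, and
\begin{align}\label{eq:cyclic}
 \la ab\ra=\la ba\ra.
\end{align}
The quadratic relations of $E$ are the spaces $R_i^\perp$. If $E$ is Koszul,
then it is the quadratic dual of $A(w)$, so that $A(w)$ is AS-regular.
Our task is thus to prove that $E$ is Koszul.

\begin{lemma}\label{lm:ann}
\leavevmode
\begin{enumerate}
\item\label{it:W3}
$W_i^3\cap(U\otimes V_{i+1}\otimes V_{i+2})=0$ for every two-dimensional
$U\subset V_i$.
\item\label{it:ann}
For $0\le p\le3$ and $0\ne a\in E_{i,i+p}$, the right annihilator of $a$ in
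$V_{i+p}^\vee$ and the left annihilator of $a$ in $V_{i-1}^\vee$ have
dimension at most $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element $x$ of the intersection in \ref{it:W3} lies in
$(R_i\cap(U\otimes V_{i+1}))\otimes V_{i+2}$. By \eqref{eq:rank} it has the
form $r\otimes v$. If it is nonzero, then a contraction in the first factor
is an element of rank one in $R_{i+1}$, which is excluded.

For \ref{it:ann}, let $x\in W_{i+p}^{4-p}$ be the contraction of $w_i$ by $a$,
which is nonzero. The right annihilator of $a$ is $U^\perp$, where
$U\subset V_{i+p}$ is the smallest subspace with $x\in U\otimes\cdots$.
We need $\dim U\ge4-p$. This follows from $\dim W_i^1=4$ for $p=0$, from
\ref{it:W3} for $p=1$, from \eqref{eq:rank} for $p=2$, and from $x\neq0$ for
$p=3$. The statement on the left follows by reversing the order of the
factors, which preserves Definition \ref{df:geometric}.
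\end{proof}

\section{Points and lines}\label{sc:lines}

All modules in this section are right $E$-modules. We use the same letter for
a linear subspace of $V_i^\vee$ and its projectivization.

\subsection{Points}

\begin{lemma}\label{lm:points}
Let $\xi_i\in V_i^\vee$ and $\xi_{i+1}\in V_{i+1}^\vee$ be nonzero elements
with $\xi_i\xi_{i+1}=0$. Then they extend to a sequence of nonzero elements
$\xi_j\in V_j^\vee$, $j\in\bZ$, unique up to scalars, such that
$\xi_j\xi_{j+1}=0$. The complex of left multiplications
\begin{align}\label{eq:periodic}
 \cdots\longrightarrow e_{j+2}E\xrightarrow{\ \xi_{j+1}\ }e_{j+1}E
 \xrightarrow{\ \xi_j\ }e_jE\longrightarrow\cdots
\end{align}
is exact, and its images have dimensions $(1,3,3,1)$.
\end{lemma}

\begin{proof}
Consider the complex
\begin{align*}
 E_{i+2,i+3}\xrightarrow{\ \xi_{i+1}\ }E_{i+1,i+3}
 \xrightarrow{\ \xi_i\ }E_{i,i+3}.
\end{align*}
The second map is the transpose of the right multiplication
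$E_{i-1,i}\to E_{i-1,i+1}$ by $\xi_i$. Both maps have rank at least 3 by
Lemma \ref{lm:ann}, and the middle term has dimension 6. Hence both ranks are
3. This gives $\xi_{i+2}$ and $\xi_{i-1}$, and the whole sequence follows by
iteration. The left multiplication by $\xi_j$ then has ranks $1,3,3,1,0$ on
the five components of $e_{j+1}E$, whose dimensions are $1,4,6,4,1$. This
implies the exactness.
\end{proof}

Let $\Gamma_i\subset\bP(V_i^\vee)$ be the reduced closed subscheme of the
elements with nonzero right annihilator in $V_{i+1}^\vee$. By
Lemma \ref{lm:points}, these are also the elements with nonzero left
annihilator in $V_{i-1}^\vee$. Both annihilators have constant dimension one
on $\Gamma_i$, so that $\xi_i\mapsto\xi_{i+1}$ is an isomorphism
\begin{align}
 \sigma\colon\Gamma_i\to\Gamma_{i+1}.
\end{align}
The reduced point scheme is the graph of $\sigma\colon\Gamma_0\to\Gamma_1$.
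One has $\Gamma_{i+4}=\Gamma_i$, but $\sigma^4$ need not be the identity.
For $\xi\in\Gamma_i$, the module
\begin{align}\label{eq:pointmodule}
 N(\xi)=e_iE/\xi E\cong(\sigma^{-1}\xi)E
\end{align}
has dimensions $(1,3,3,1)$, and it is linear by \eqref{eq:periodic}.

\begin{lemma}\label{lm:degree}
If $D$ is a one-dimensional irreducible component of $\Gamma_i$, then the
degree $d_j$ of the curve $\sigma^jD\subset\bP(V_{i+j}^\vee)$ does not depend
on $j$.
\end{lemma}

\begin{proof}
Let $L_j$ be the pull-back of $\cO(1)$ by $\sigma^j$ to the normalization of
$D$. The component of \eqref{eq:periodic} in degree $i+j+4$ gives an exact
complex of vector bundles with terms
\begin{align*}
 E_{i+j+p,\,i+j+4}\otimes(L_j\otimes\dots\otimes L_{j+p-1})^{-1},
 \qquad 0\le p\le4.
\end{align*}
Taking degrees, one finds $d_{j+3}-3d_{j+2}+3d_{j+1}-d_j=0$. Hence $d_j$ is a
polynomial in $j$. It is bounded, since $\Gamma_0,\dots,\Gamma_3$ have
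finitely many components.
\end{proof}

\subsection{Lines}

Let $\Lambda_i\subset\bP(R_i)$ be the set of relations of rank two. It is
closed since there are no relations of rank one. Matrices of rank at most two
have codimension 4 among $4\times4$ matrices, so that
\begin{align}\label{eq:dimLambda}
 \dim\Lambda_i\ge1.
\end{align}
For $r=u_1\otimes z_1+u_2\otimes z_2\in\Lambda_i$, we define the
\emph{source} and the \emph{target} of $r$ as the projective lines
\begin{align}
 s(r)=\{u_1=u_2=0\}\subset\bP(V_i^\vee),\qquad
 t(r)=\{z_1=z_2=0\}\subset\bP(V_{i+1}^\vee).
\end{align}
Each of them determines $r$ by \eqref{eq:rank}.

For a two-dimensional $U\subset V_i$, the component of degree $i+p$ of
$e_iE/U^\perp E$ is dual to $W_i^p\cap(U\otimes\cdots)$ for $p\ge1$. By
\eqref{eq:rank} and Lemma \ref{lm:ann}, this module has dimensions $(1,2,1)$
if $U^\perp$ is the source of some $r$, and $(1,2)$ otherwise. It follows that
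the cyclic modules with dimensions $(1,2,1)$ generated in degree $i$ are
exactly the modules
\begin{align}
 N(r)=e_iE/s(r)E,\qquad r\in\Lambda_i.
\end{align}
One has $N(r)_{i+2}=(\bk r)^\vee$, and $t(r)$ is the annihilator of
$N(r)_{i+1}$ in $V_{i+1}^\vee$.

\begin{lemma}\label{lm:step}
Let $r\in\Lambda_i$ and $\xi\in s(r)\cap\Gamma_i$. Then there is an exact
sequence
\begin{align}\label{eq:step}
 0\to N(r^+)\to N(\xi)\to N(r)\to0
\end{align}
with $r^+\in\Lambda_{i+1}$, and $t(r^+)$ contains the point
$\sigma^{-2}\xi\in\Gamma_{i-2}=\Gamma_{i+2}$.
\end{lemma}

\begin{proof}
The kernel $s(r)E/\xi E$ is generated by one element of degree $i+1$ and has
dimensions $(1,2,1)$. Hence it is of the form $N(r^+)$. For $a\in E_{i,i+2}$,
the identity \eqref{eq:cyclic} gives
\begin{align*}
 \la(\sigma^{-1}\xi)\,a\,(\sigma^{-2}\xi)\ra
 =\la(\sigma^{-2}\xi)(\sigma^{-1}\xi)\,a\ra=0.
\end{align*}
By \eqref{eq:pointmodule}, the element $\sigma^{-2}\xi$ annihilates
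$N(\xi)_{i+2}$, which contains $N(r^+)_{i+2}$.
\end{proof}

Straight lines in $\Gamma_i$ need separate attention.

\begin{lemma}\label{lm:straight}
Let $\lambda\subset\Gamma_i$ be a projective line.
\begin{enumerate}
\item All the curves $\sigma^j\lambda$ are projective lines, and the tensors
$\xi\otimes\sigma\xi$ for $\xi\in\lambda$ span a three-dimensional subspace of
$\lambda\otimes\sigma\lambda$.
\item There is $r_\lambda\in\Lambda_i$ with $s(r_\lambda)=\lambda$ and
$t(r_\lambda)=\sigma^{-3}\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of the multiplication $\lambda\otimes V_{i+1}^\vee\to E_{i,i+2}$
has dimension
\begin{align}\label{eq:kernel}
 2+\dim R_i\cap(\lambda^\perp\otimes V_{i+1})\le3,
\end{align}
and contains the span $K$ of the tensors $\xi\otimes\sigma\xi$. Let $e\ge2$ be
the dimension of the vector space spanned by $\sigma\lambda$. The dual of $K$
is the product of a two-dimensional and an $e$-dimensional space of sections
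of line bundles on $\lambda$. Comparing orders of vanishing at a point, one
has $\dim K\ge e+1$. Hence $e=2$, $\dim K=3$, and equality holds in
\eqref{eq:kernel}. Together with the same argument for $\sigma^{-1}$, this
proves the first statement and gives $r_\lambda$ with $s(r_\lambda)=\lambda$.

Put $\lambda_j=\sigma^j\lambda$. By the first statement, the product
$\lambda_{-2}\lambda_{-1}\subset E_{i-2,i}$ is spanned by one element
$\theta$. By Lemma \ref{lm:ann}, it is nonzero, and one can write $\theta=ab$
with either factor a prescribed nonzero element of $\lambda_{-2}$ or
$\lambda_{-1}$ respectively. Hence $\theta\lambda=0$ and
$\lambda_{-3}\theta=0$. The left multiplication by $\theta$ therefore induces
a map $N(r_\lambda)_{i+2}\to E_{i-2,i+2}$ of one-dimensional spaces, which is
nonzero by the Frobenius property. For $c\in V_i^\vee$ and
$\zeta\in\lambda_{-3}\subset V_{i+1}^\vee$, one has
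$\la\theta c\zeta\ra=\la\zeta\theta c\ra=0$. Thus $\lambda_{-3}$ annihilates
$N(r_\lambda)_{i+1}$, which means $t(r_\lambda)=\lambda_{-3}$.
\end{proof}

\subsection{Lines meeting a curve of points}

Assume in this subsection that the point scheme is infinite. Let $Z_i$ be the
union of the irreducible components of $\Gamma_i$ of maximal dimension. Then
$\sigma Z_i=Z_{i+1}$ and $Z_{i+4}=Z_i$. Consider the closed subset
\begin{align}
 C_i=\{r\in\Lambda_i\mid s(r)\cap Z_i\ne\emptyset\}
\end{align}
of $\bP(R_i)$. If $\dim Z_i\ge2$, then $C_i=\Lambda_i$.

\begin{lemma}\label{lm:closure}
If $r\in\Lambda_i$ and $t(r)$ meets $Z_{i+1}$, then $r\in C_i$.
\end{lemma}

\begin{proof}
We may assume $\dim Z_i=1$. Write $r=u_1\otimes z_1+u_2\otimes z_2$, and take
a component $D$ of $Z_i$ such that $\sigma D$ meets $t(r)$. Suppose that
$s(r)$ does not meet $D$, since otherwise we are done. Let $L_0$ and $L_1$ be
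the line bundles on the normalization of $D$ defined in the proof of
Lemma \ref{lm:degree}. The sections $u_1,u_2$ of $L_0$ have no common zero,
and
\begin{align*}
 u_1z_1+u_2z_2=0\quad\text{in } H^0(L_0\otimes L_1).
\end{align*}
Hence $(z_1,z_2)=(u_2f,-u_1f)$ for a section $f$ of $L_1\otimes L_0^{-1}$.
This line bundle has degree zero by Lemma \ref{lm:degree}, and $f$ vanishes at
a common zero of $z_1$ and $z_2$. It follows that $f=0$, so that $\sigma D$ is
the line $t(r)$.

By Lemma \ref{lm:straight}, the curve $\lambda=\sigma^3t(r)\subset Z_i$ is a
line and $t(r_\lambda)=t(r)$. Since the target determines the relation, one
has $r=r_\lambda$ and $s(r)=\lambda\subset Z_i$.
\end{proof}

\begin{proposition}\label{pr:linear}
The module $N(r)$ is linear for every $i$ and every $r\in C_i$.
\end{proposition}

\begin{proof}
We show by induction on $a$ that $T_a(N(r))_j=0$ for $j>i+a$, for all $i$ and
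all $r\in C_i$. This is clear for $a=0$. Choose $\xi\in s(r)\cap Z_i$ and
form the sequence \eqref{eq:step}. Lemmas \ref{lm:step} and \ref{lm:closure}
show that $r^+\in C_{i+1}$. In the exact sequence
\begin{align*}
 T_a(N(\xi))_j\to T_a(N(r))_j\to T_{a-1}(N(r^+))_j,
\end{align*}
the first term vanishes since $N(\xi)$ is linear, and the last one vanishes by
the induction hypothesis.
\end{proof}

\begin{proposition}\label{pr:many}
Either $C_i$ is infinite for every $i$, or some $Z_i$ contains a projective
line $\lambda$ with $\sigma^4\lambda=\lambda$.
\end{proposition}

\begin{proof}
Suppose that $C_i$ is finite. Then $\dim Z_i=1$ by \eqref{eq:dimLambda}.
For $\xi\in Z_i$, the space
\begin{align*}
 R_\xi=R_i\cap(\xi^\perp\otimes V_{i+1})
\end{align*}
is dual to $N(\xi)_{i+2}$, and hence is a three-dimensional space of
$3\times4$ matrices. The variety $\Delta$ of such matrices of rank at most two
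has codimension 2 and degree 6. Thus the plane $\bP(R_\xi)$ meets $\Delta$,
and $\xi$ lies on the source of an element of $C_i$. It follows that $Z_i$ is
a union of projective lines. Let $\lambda$ be one of them, and put
$\mu=\sigma^{-4}\lambda\subset Z_i$, so that $t(r_\lambda)=\sigma\mu$. We show
$\lambda=\mu$ by excluding the two other possibilities.

Suppose first that $\lambda$ and $\mu$ are distinct and meet. Then they span a
plane $\{x=0\}$, and $\sigma\lambda$ and $\sigma\mu$ span a plane $\{x'=0\}$.
The intersection of $\lambda\otimes\sigma\lambda$ and $\mu\otimes\sigma\mu$ is
one-dimensional. By Lemma \ref{lm:straight}, the tensors
$\xi\otimes\sigma\xi$ for $\xi\in\lambda\cup\mu$ therefore span a space of
dimension at least 5. Since $R_i$ vanishes on them, the map
\begin{align*}
 R_i\to(V_i/\bk x)\otimes(V_{i+1}/\bk x')
\end{align*}
has rank at most $9-5=4$. Its kernel gives a pencil of relations of the form
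$x\otimes a+b\otimes x'$. They have rank two, and their sources lie in the
plane $\{x=0\}$ and hence meet $\lambda$. This contradicts the finiteness of
$C_i$.

Suppose next that $\lambda$ and $\mu$ are disjoint. Take any $\xi\in\lambda$,
and a basis $u_1,u_2,y$ of $\xi^\perp$ with $u_1,u_2\in\lambda^\perp$. Write
the elements of $R_\xi$ as
\begin{align*}
 r=u_1\otimes a_1(r)+u_2\otimes a_2(r)+y\otimes b(r).
\end{align*}
Since $r$ vanishes on the graph of $\sigma|_\lambda$, one has
$b(r)\in(\sigma\lambda)^\perp$. The kernel of $b$ is $\bk r_\lambda$, so that
$b$ maps $R_\xi$ onto $(\sigma\lambda)^\perp$. The elements $a_1(r_\lambda)$
and $a_2(r_\lambda)$ span $(\sigma\mu)^\perp$, which is a complement of
$(\sigma\lambda)^\perp$. Hence, near $r_\lambda$, the $3\times3$ minors of $r$
generate the same ideal as the two coordinates of $b(r)$. In other words,
$r_\lambda$ is a reduced isolated point of $\bP(R_\xi)\cap\Delta$. As
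$\deg\Delta>1$, the intersection contains another point $r$. Its source is
different from $\lambda$, and so meets $\lambda$ exactly in $\xi$. Varying
$\xi$, we again obtain infinitely many elements of $C_i$.
\end{proof}

\section{From curves of lines to Koszulity}\label{sc:koszul}

A single linear module $N(r)$ gives no direct control over the simple modules,
because the nonlinear syzygies of $S_i$ could cancel against linear syzygies of
$S_{i+2}$. We show that this cannot happen along a complete curve.

\begin{proposition}\label{pr:koszul}
Suppose that for every $i$, there is a complete integral curve
$C\subset\Lambda_i$ such that $N(r)$ is linear for all $r\in C$. Then $E$ is
Koszul.
\end{proposition}

\begin{proof}
Suppose not. Choose $i$, $j$ and $a$ such that
\begin{align*}
 T_a(S_i)_j\ne0,\qquad a<m:=j-i,
\end{align*}
with $m$ as small as possible. Note that $a\ge1$. Let $C\subset\Lambda_i$ be a
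curve as in the statement. Since all relations on $C$ have rank exactly two,
the modules $N(r)$ are the fibers of a sheaf of $E$-modules
\begin{align*}
 \cN=\cN_i\oplus\cN_{i+1}\oplus\cN_{i+2},\qquad
 \cN_i=\cO_C,\qquad\cN_{i+2}=\cO_C(1),
\end{align*}
where $\cN_{i+1}$ is locally free of rank two and $\cO_C(1)$ is the restriction
of the hyperplane bundle of $\bP(R_i)$.

Tensor $\cN$ with a resolution of the left module $S_j$ by finitely generated
projective modules. This gives a complex of vector bundles on $C$ in
non-negative homological degrees, whose homology sheaves we denote by
$T_b(\cN)_j$. Each of its fibers is exact in degrees $b<m$ by assumption.
Hence
\begin{align}\label{eq:vanishing}
 T_b(\cN)_j=0\qquad\text{for } b<m.
\end{align}
Put $\cN^+=\cN_{i+1}\oplus\cN_{i+2}$. The exact sequence
$0\to\cN^+\to\cN\to S_i\otimes\cO_C\to0$ and \eqref{eq:vanishing} give
\begin{align}\label{eq:trivial}
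 T_{a-1}(\cN^+)_j\cong T_a(S_i)_j\otimes\cO_C.
\end{align}
On the other hand, the exact sequence
$0\to S_{i+2}\otimes\cO_C(1)\to\cN^+\to S_{i+1}\otimes\cN_{i+1}\to0$
gives an exact sequence
\begin{align*}
 T_{a-1}(S_{i+2})_j\otimes\cO_C(1)\to T_{a-1}(\cN^+)_j
 \to T_{a-1}(S_{i+1})_j\otimes\cN_{i+1}.
\end{align*}
The last term vanishes by the minimality of $m$. Hence the nonzero trivial
bundle \eqref{eq:trivial} is a quotient of a direct sum of copies of
$\cO_C(1)$. This is impossible, since $\Hom(\cO_C(1),\cO_C)=0$.
\end{proof}

The second alternative in Proposition \ref{pr:many} can be treated directly.

\begin{proposition}\label{pr:invariant}
Suppose that the point scheme is infinite and that some $Z_i$ contains a
projective line $\lambda$ with $\sigma^4\lambda=\lambda$. Then $E$ is Koszul.
\end{proposition}

\begin{proof}
Put $\lambda_j=\sigma^{j-i}\lambda\subset Z_j$ and $r_j=r_{\lambda_j}\in C_j$.
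Lemma \ref{lm:straight} gives $s(r_j)=\lambda_j$ and
$t(r_j)=\sigma^{-3}\lambda_j=\lambda_{j+1}$. Hence
\begin{align*}
 \lambda_jV_{j+1}^\vee=r_j^\perp=V_j^\vee\lambda_{j+1}
 \quad\text{in } E_{j,j+2},
\end{align*}
and $I=\bigoplus_j\lambda_jE$ is a two-sided ideal with $e_j(E/I)=N(r_j)$.
The products of consecutive generating spaces of $E/I$ are perfect pairings
between two-dimensional spaces. Choosing bases one index after another, we can
identify $E/I$ with the $\bZ$-algebra of the exterior algebra on two
generators. Therefore each $S_j$ has a resolution whose $a$-th term is
$N(r_{j+a})^{\oplus(a+1)}$. These terms are linear over $E$ by
Proposition \ref{pr:linear}, and are generated in degree $j+a$. The spectral
sequence for $\Tor$ shows that $S_j$ is linear over $E$.
\end{proof}

\section{Quintuples and regular algebras}\label{sc:proof}

\begin{proof}[Proof of Theorem \ref{th:main}.\ref{it:regular}]
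If every $C_i$ is infinite, then it contains a complete integral curve, and $E$
is Koszul by Propositions \ref{pr:linear} and \ref{pr:koszul}. Otherwise $E$ is
Koszul by Propositions \ref{pr:many} and \ref{pr:invariant}. As explained in
Section \ref{sc:frobenius}, it follows that $A(w)$ is Koszul and AS-regular.
The dimensions of its components are read off from \eqref{eq:resolution}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:graded}]
Each $w_i$ is obtained from $w$ by applying powers of $\varphi$ to the factors,
and the power applied to the factor $V_j$ depends only on $j$. Hence $A(w)$ is
isomorphic to the $\bZ$-algebra associated with $TV/(R_0)$, and
Theorem \ref{th:main}.\ref{it:regular} applies when the point scheme is
infinite.
\end{proof}

Recall that a Noetherian connected graded algebra $S$ of GK-dimension 4 is
\emph{Cohen--Macaulay} if
\begin{align}
 \min\{a\mid\Ext_S^a(M,S)\ne0\}=4-\GKdim M
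\end{align}
for every nonzero finitely generated graded left or right module $M$. The next
lemma is essentially contained in \cite{LS,SV2}, and we include the short
proof.

\begin{lemma}\label{lm:CM}
Let $S=TV/(R)$ be a Noetherian Cohen--Macaulay algebra whose associated
$\bZ$-algebra is quadratic AS-regular of dimension 4. Then $R$ satisfies
\eqref{eq:rank}.
\end{lemma}

\begin{proof}
A Noetherian AS-regular algebra of global dimension and GK-dimension 4 is a
domain \cite[Theorem 3.9]{ATV2}, which settles the case $\dim U=1$.
The Hilbert series of a finitely generated graded module is an integral Laurent
polynomial divided by $(1-t)^4$. The order of its pole at $t=1$ is the
GK-dimension, and the multiplicity is a positive integer.

Let $u_1,u_2$ be a basis of $U$. The module $H=S/u_1S$ has Hilbert series
$(1-t)^{-3}$. If $\GKdim M\le2$, then $\Hom(M,S)=\Ext^1(M,S)=0$, and hence
$\Hom(M,H)=0$. Thus the submodule of $H$ generated by $u_2$ has GK-dimension 3
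and multiplicity one, so that $\GKdim S/US\le2$.

Let $K$ be the kernel of $U\otimes S(-1)\to S$, so that
$K_2=R\cap(U\otimes V)$. A nonzero element of $K_2$ gives an injection
$S(-2)\to K$. Its cokernel $M$ has Hilbert series $h_{S/US}(t)-(1-t)^{-2}$, so
that $\GKdim M\le2$. Hence the injection splits, and $M=0$ since
$\Hom(M,S)=0$. This shows $\dim K_2\le1$. The other inequality is proved in the
same way with left modules.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}.\ref{it:bijection}]
We recall the construction of the potential from \cite{BP}. Let $A$ be a
quadratic AS-regular $\bZ$-algebra of dimension 4, and put $V_i=A_{i,i+1}$ for
$i\in\bZ$. Let $W_i^p\subset V_i\otimes\dots\otimes V_{i+p-1}$ be the spaces in
its Koszul complexes, and choose generators $w_i$ of $W_i^4$. By the Frobenius
property, $W_i^p$ is the space of contractions of $w_i$, and the tensors
\begin{align*}
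 w_i\in V_i\otimes W_{i+1}^3,\qquad w_{i+1}\in W_{i+1}^3\otimes V_{i+4}
\end{align*}
are nondegenerate. They give an isomorphism $V_{i+4}\cong V_i$ under which
$w_{i+1}$ is the cyclic permutation of $w_i$. Hence $A\cong A(w_0)$, and $w_0$
is geometric if $A$ satisfies \eqref{eq:rank}. If $A=A(w)$ with $w$ as in
Theorem \ref{th:main}.\ref{it:regular}, then $E$ is the quadratic dual of $A$,
and the construction returns $\bk w$. This proves the bijectivity. The last
assertion is Lemma \ref{lm:CM}.
\end{proof}

\begin{remark}
The condition \eqref{eq:rank} cannot be omitted from
Theorem \ref{th:main}.\ref{it:regular}. Take the Frobenius algebra with
dimensions $(1,3,3,1)$ defined by $x^{\otimes3}+y^{\otimes3}+z^{\otimes3}$, and
form its graded tensor product with the exterior algebra on one generator. The
resulting potential satisfies the first condition of
Definition \ref{df:geometric} and has infinitely many points. Its algebra is a
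polynomial extension of $\bk\la x,y,z\ra/(x^2,y^2,z^2)$, which has exponential
growth.
\end{remark}

\section{Compact moduli of quintuples}\label{sc:moduli}

\begin{proof}[Proof of Theorem \ref{th:main}.\ref{it:semistable}]
Given a one-parameter subgroup of $\prod_i\SL(V_i)$, choose eigenbases
$\xi_{i,0},\dots,\xi_{i,3}$ of $V_i^\vee$ with weights
$a_{i,0}\ge\dots\ge a_{i,3}$, so that $\sum_pa_{i,p}=0$. Fix $i$. By
Lemma \ref{lm:ann}.\ref{it:ann}, a nonzero element of $E_{i,i+p}$ cannot
annihilate all of $\xi_{i+p,0},\dots,\xi_{i+p,p}$. Hence one can successively
choose $q_p\le p$ for $p=0,\dots,3$ such that
\begin{align*}
 \la\xi_{i,q_0}\,\xi_{i+1,q_1}\,\xi_{i+2,q_2}\,\xi_{i+3,q_3}\ra\ne0.
\end{align*}
This gives a coordinate function which is nonzero on $w$ and has weight at
least $b_i=\sum_pa_{i+p,p}$. Since
\begin{align*}
 b_0+b_1+b_2+b_3=\sum_{i,p}a_{i,p}=0,
\end{align*}
one of these four coordinate functions has non-negative weight. The same holds
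for the inverse subgroup, and $w$ is semistable by the Hilbert--Mumford
criterion.
\end{proof}

For the potentials of commutative complete intersections of four quadrics in
characteristic zero, compare the semistability of associated forms proved by
Fedorchuk \cite{Fe}.

Let $F\subset\bP(V_0\otimes V_1\otimes V_2\otimes V_3)$ be the closed subset
defined by $\dim R_i\le6$. The geometric potentials form an open subset of $F$,
since the subspaces $U$ in \eqref{eq:rank} range over complete varieties. Those
with infinite point scheme form a closed subset $F_\infty$ of this open set, by
semicontinuity of fiber dimension. We give $F_\infty$ the reduced structure.

\begin{definition}
The \emph{compact moduli of quintuples} $\Mbar$ is the geometric invariant
theory quotient of the closure of $F_\infty$ by $\prod_{i=0}^3\SL(V_i)$.
\end{definition}

\begin{corollary}
The quotient $[F_\infty/\prod_i\GL(V_i)]$ is an algebraic stack of finite type.
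It carries a flat family of quadratic AS-regular $\bZ$-algebras of dimension 4,
in which every such algebra satisfying \eqref{eq:rank} and having infinitely
many points occurs exactly once. It admits a natural dominant morphism to the
projective scheme $\Mbar$.
\end{corollary}

\begin{proof}
The spaces $R_i$ form equivariant vector bundles on $F_\infty$, and define a
sheaf of $\bZ$-algebras with coherent components. Their fibers have constant
dimension by Theorem \ref{th:main}.\ref{it:regular}, so that they are locally
free on the reduced scheme $F_\infty$. The remaining assertions follow from the
other two parts of Theorem \ref{th:main}.
\end{proof}

\end{document}
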